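\documentclass[10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\sg}{sg}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Analytic actions on the circle of Dehn fillings of free groups}
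\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for every word $w$ and all large $n$, the one-relator group
$\langle a_1,\ldots,a_k\mid w^n\rangle$ acts faithfully on the circle by real-analytic
diffeomorphisms. The same holds with any finite number of independent relators
$w_j^{n_j}$, provided no $w_j$ lies in the commutator subgroup. We use this to embed
lattices of Bourdon's buildings in $\Diff^\omega_+(S^1)$, and to find hyperbolic
subgroups of $\Diff^\omega_+(S^1)$ which neither split nor embed in a covering group of
$PSL_2(\R)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=\Diff^\omega_+(S^1)$ denote the group of orientation preserving real-analytic
diffeomorphisms of $S^1=\R/\Z$. It is an open problem to decide which finitely generated
groups embed in $G$, and many algebraic questions which are settled for smooth
diffeomorphisms remain open for analytic ones (see \cite{FS} and \cite[Section 11]{Na}).
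Relations are hard to produce in $G$, since an identity which holds on an arc must hold
on the whole circle.

Several classes of subgroups are well understood. The solvable ones were described by Ghys
\cite{Gh} and by Burslem and Wilkinson \cite{BW}. Deroin \cite{De} proved that a finitely
generated subgroup which is locally discrete and expanding is conjugate to a uniform
lattice in a finite cover of $PSL_2(\R)$. Locally discrete subgroups with infinitely many
ends are studied in \cite{A+}. Cantat, Cerveau, Guirardel and Souto \cite{CCGS} embedded
surface groups in the group of analytic germs. However, every hyperbolic subgroup of $G$
that we know of in the literature either embeds in a cover of $PSL_2(\R)$, or is obtained
by ping-pong or bending and therefore splits over a virtually cyclic group. This leaves
open whether there are any others, and in particular whether one-relator groups with
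torsion or lattices of hyperbolic buildings act faithfully. Virtual embeddings in
right-angled Artin groups \cite{Wi} do not decide the matter, because the Artin group of
the path with four vertices already has no faithful $C^2$ action on the circle \cite{BKK}.

The purpose of this paper is to solve the embedding problem for a large class of small
cancellation groups, namely the long Dehn fillings of free groups described below.

Let $F$ be the free group on $a_1,\ldots,a_k$, with $k\geq 2$. We call nontrivial elements
$w_1,\ldots,w_r\in F$ \emph{independent} if none is a proper power and $w_i$ is not
conjugate to $w_j^{\pm1}$ for $i\neq j$. The corresponding Dehn fillings are the groups
\begin{equation}
\label{filling}
\Gamma(n_1,\ldots,n_r)=\langle a_1,\ldots,a_k\mid w_1^{n_1},\ldots,w_r^{n_r}\rangle .
\end{equation}
For large $n_j$ this presentation is $C'(1/6)$, so the group is hyperbolic. Moreover any
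given nontrivial element of $F$ survives in it once the $n_j$ are large enough
\cite[Chapter V]{LS}. Our main result is the following.

\begin{thm}
\label{main}
Let $w_1,\ldots,w_r\in F$ be independent, and suppose that either
\begin{enumerate}[(i)]
\item $r=1$, or
\item no $w_j$ lies in $[F,F]$.
\end{enumerate}
Then there is $n_0$ such that $\Gamma(n_1,\ldots,n_r)$ embeds in $\Diff^\omega_+(S^1)$
whenever all $n_j\geq n_0$.
\end{thm}

Some hypothesis is needed when $r>1$, even for actions by homeomorphisms
(Remark \ref{necessary}). Recall that $\alpha$ is \emph{Diophantine} if
$\dist(m\alpha,\Z)\geq cm^{-\tau}$ for some $c,\tau>0$ and all $m\geq1$. Both cases of
Theorem \ref{main} follow from one criterion.

\begin{thm}
\label{criterion}
Let $w_1,\ldots,w_r\in F$ be independent. Suppose there is an injective homomorphism
$\rho:F\to G$ such that every $\rho(w_j)$ has Diophantine rotation number. Then
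$\Gamma(n_1,\ldots,n_r)$ embeds in $G$ whenever all the $n_j$ are sufficiently large.
\end{thm}

In particular, there are hyperbolic subgroups of $G$ of neither of the two kinds mentioned
above.

\begin{cor}
\label{examples}
\begin{enumerate}[(a)]
\item For each $d$, the group $G$ contains a hyperbolic group with Serre's property FA
which embeds neither in $GL_d(\C)$ nor in any covering group of $PSL_2(\R)$.
\item Let $q\geq3$. For all large $n$, the group $G$ contains a uniform lattice of
Bourdon's building $I_{2n,q}$, and every uniform lattice of this building has a subgroup
of finite index which embeds in $G$. These are hyperbolic groups whose boundary is the
Menger curve.
\end{enumerate}
\end{cor}

The plan of the proof is borrowed from Thurston's hyperbolic Dehn surgery theorem
\cite{Th}. We study the actions of $F$ in which each $w_j$ is conjugate to a rotation,
and show that the angles of these rotations can be moved to any nearby values. The
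linearized problem is solved by pushing the complex singularities of a vector field away
from the real circle. As with Ruelle's transfer operators \cite{Ru}, the gain in domain
leaves a compact error. The nonlinear problem is then solved by the Newton iteration of
Kolmogorov, Arnold and Moser \cite{Ar,Mo}. Unlike in Thurston's theorem, discreteness is
not available to prove faithfulness. We remove unwanted relations one at a time instead,
using infinitesimal deformations with prescribed poles.

The bound $n_0$ we obtain is not effective, and we were not able to treat small exponents.
In particular, we do not know whether every one-relator group with torsion embeds in $G$.

\subsection{Organization of the paper} In section 2 we set up the equations and prove the
expansion property on which everything else rests. In section 3 we solve the linear and
nonlinear equations and construct the deformations with poles. In section 4 we deduce
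Theorems \ref{criterion} and \ref{main}, and then Corollary \ref{examples}.

\section{Actions in which the relators are rotations.}

In this section we introduce the notation used in the rest of the paper. We write
$R_\alpha(x)=x+\alpha$. Vector fields on $S^1$ are identified with functions, so that
$f^*u=(u\circ f)/f'$ and $f_*=(f^{-1})^*$.

We may assume that the $w_j$ are cyclically reduced. We may also assume that every
generator appears in some $w_j$: if $b$ does not appear and $a$ does, apply the
automorphism $a\mapsto ab$ of $F$.

\subsection{Solutions and tangent vectors}
An \emph{occurrence} $o$ is a position in one of the words. We write $w_{j(o)}$ for that
word and $a(o)^{\sg(o)}$ for the letter in that position, where $a(o)$ is a generator and
$\sg(o)=\pm1$. Let $f_o$ be the prefix of $w_{j(o)}$ which ends just before the letter if
$\sg(o)=1$, and just after it if $\sg(o)=-1$. In the Cayley tree of $F$, the edges from
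$f_o$ to $f_oa(o)$ with $j(o)=j$ form a fundamental domain for the action of $w_j$ on its
axis.

A \emph{configuration} $p=(\rho,h,\alpha)$ consists of a homomorphism $\rho:F\to G$,
elements $h_1,\ldots,h_r\in G$ and numbers $\alpha_1,\ldots,\alpha_r\in\R$. It is a
\emph{solution} if
\[ \rho(w_j)=h_jR_{\alpha_j}h_j^{-1}\qquad\text{for all } j. \]
The \emph{partial maps} of $w_j$ are the diffeomorphisms $\rho(f)^{-1}h_j$, where $f$ runs
over the prefixes of $w_j$, including $1$ and $w_j$. Together they determine $\rho$ and
$h$. Among them are the maps
\[ \varphi_o=\rho(f_o)^{-1}h_{j(o)}. \]

A \emph{tangent vector} $U=(u,v,\beta)$ consists of analytic vector fields $u_a$, one for
each generator, analytic vector fields $v_1,\ldots,v_r$, and $\beta\in\R^r$. For small $U$
we let $p+U$ be the configuration obtained by the substitutions
\[ \rho(a)\mapsto(\id-u_a)^{-1}\rho(a),\qquad h_j\mapsto h_j\circ(\id+v_j),\qquad
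\alpha\mapsto\alpha+\beta. \]
We extend $u$ to $F$ by the rule $u(gg')=u(g)+\rho(g)_*u(g')$. In $p+\eps U$, an element
$g\in F$ then acts by $(\id+\eps u(g)+O(\eps^2))\circ\rho(g)$. The linearization of our
equations is the operator
\begin{equation}
\label{defD}
(D_pU)_j=\sum_{j(o)=j}\sg(o)\,\varphi_o^*u_{a(o)}-v_j+(R_{\alpha_j})_*v_j-\beta_j .
\end{equation}
We write $D_p^0$ for its restriction to the tangent vectors with $\beta=0$.

\subsection{Expansion}
The following condition says that a singularity lying over a certain arc can be traded
for singularities which are further from the real circle.

\begin{defn}
\label{expanding}
A configuration is \emph{expanding} if there are weights $b_j>0$, occurrences $o_j$ in
$w_j$, closed arcs $I_j\subset S^1$, a number $\lambda\in(1,2]$ and an integer $N$ such
that, for each $j$,
\begin{enumerate}[(i)]
\item $b_j\,(\varphi_o^{-1}\varphi_{o_j})'>\lambda^2\,b_{j(o)}$ on $I_j$, for every
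$o\neq o_j$ with $a(o)=a(o_j)$;
\item for every $x\in S^1$, one of the points $x+l\alpha_j$ with $0\leq l<N$ lies in the
interior of $I_j$.
\end{enumerate}
\end{defn}
Both conditions persist, with the same data, under $C^1$-small changes of $p$.

\begin{lemma}
\label{faithfulexp}
Let $p$ be a solution with $\rho$ injective.
\begin{enumerate}[(a)]
\item If $o\neq o'$ and $a(o)=a(o')$, then $\varphi_{o'}^{-1}\varphi_o$ is not a rotation.
\item $p$ is expanding.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The element $f_o^{-1}w_{j(o)}f_o$ acts by $\varphi_oR_{\alpha_{j(o)}}\varphi_o^{-1}$.
If $\varphi_{o'}^{-1}\varphi_o$ were a rotation, this element would commute with
$f_{o'}^{-1}w_{j(o')}f_{o'}$ in $G$, and hence in $F$. Independence then gives
$j(o)=j(o')=j$ and $f_of_{o'}^{-1}\in\langle w_j\rangle$. The edges corresponding to $o$
and $o'$ are therefore in the same $\langle w_j\rangle$-orbit, so $o=o'$.

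(b) Set $m_o=\log\varphi_o'\circ\varphi_o^{-1}$. By (a), $m_o-m_{o'}$ is not constant when
$o,o'$ are distinct occurrences of the same generator. Choose a generator $g_i$ appearing
in $w_i$, for each $i$. Consider the tuples $(o^1,\ldots,o^r)$ such that $a(o^i)=g_i$ and
$i\mapsto j(o^i)$ is a permutation. There is at least one such tuple, and the analytic
functions $\sum_i m_{o^i}(x_i)$ on $(S^1)^r$ attached to different tuples are different.
Fix $(x_1,\ldots,x_r)$ at which their values are all different, and let
$(o^1,\ldots,o^r)$ be the tuple with the largest value.

We now use the standard duality for the assignment problem. Form a directed graph on
$\{1,\ldots,r\}$ with an arrow from $j(o^i)$ to $j(o)$ of length
$m_{o^i}(x_i)-m_o(x_i)$, for each $i$ and each occurrence $o\neq o^i$ of $g_i$. A simple
directed cycle describes a passage to another tuple, so it has positive length. This
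remains true after subtracting a small $\delta>0$ from the length of each arrow. Let
$\log b_j$ be the least modified length of a directed path, possibly empty, ending at
$j$. Then
\[ m_o(x_i)+\log b_{j(o)}\leq m_{o^i}(x_i)+\log b_{j(o^i)}-\delta \]
for every arrow. For $j=j(o^i)$, put $o_j=o^i$ and let $I_j$ be a small arc around
$\varphi_{o^i}^{-1}(x_i)$. Then (i) holds for $\lambda$ close to $1$. Since $\rho$ is
injective, each $\alpha_j$ is irrational, and so (ii) holds for large $N$.
\end{proof}

\subsection{Strips}
Fix an expanding solution $p_0$ and data as in Definition \ref{expanding}. Let
\[ A_j(s)=\{z\in\C/\Z:\ |\Im z|<b_js\}. \]
We write $\cB_s$ for the Banach space of tuples $(f_1,\ldots,f_r)$, where $f_j$ is a
bounded holomorphic function on $A_j(s)$ which is real on $S^1$. We write $\cA_s(p)$ for
the space of tangent vectors such that each $v_j$ extends to a bounded holomorphic
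function on $A_j(s)$ and each $\varphi_o^*u_{a(o)}$ extends to one on $A_{j(o)}(s)$. Its
norm is the maximum of these sup norms and $|\beta|$. Both norms are denoted by
$\|\cdot\|_s$. Clearly $D_p$ maps $\cA_s(p)$ to $\cB_s$.

Suppose that, for two configurations $p$ and $\tilde p$, the partial maps of each $w_j$
extend holomorphically to $A_j(s)$. We let $d_s(p,\tilde p)$ be the maximum of
$|\alpha-\tilde\alpha|$ and the $C^2$ distances between corresponding partial maps on
these strips, and we set
\[ \cU(s,\eta)=\{p:\ d_s(p,p_0)\leq\eta\}. \]

Take $s_0$ and $\eta$ small, and let $p\in\cU(s,\eta)$ with $s\leq2s_0$. Then $p$ is
expanding with the same data. The derivative of each partial map has real part bounded
below by a positive constant. Hence the partial map is injective on its strip, and its
image is the region between two graphs over $S^1$. Moreover
$\varphi_o(x+iy)=\varphi_o(x)+iy\varphi_o'(x)+O(y^2)$, uniformly in $p$. Together with
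Definition \ref{expanding}(i), this gives a constant $c_0>0$ such that
\begin{equation}
\label{separation}
\dist\bigl(\varphi_{o_j}(I_j\pm ib_jt),\ \varphi_o(A_{j(o)}(t^+))\bigr)\geq c_0t,
\qquad t^+=\min(\lambda t,s),
\end{equation}
for all $0<t\leq s$ and all $o\neq o_j$ with $a(o)=a(o_j)$.

\section{Deformations of expanding solutions.}

In this section $\cD$ stands for one of the operators $D$ and $D^0$. In the second case,
all tangent vectors are understood to have $\beta=0$.

\subsection{The linear equation}
Expansion takes care of all but finitely many Fourier modes. For the remaining ones we
need an assumption.

\begin{defn}
A solution $p_0$ is \emph{regular for $\cD$} if it is expanding and there is $s_*>0$ such
that $\cD_{p_0}(\cA_{s_*}(p_0))$ contains every tuple of real trigonometric polynomials.
\end{defn}

\begin{prop}
\label{linear}
Let $p_0$ be regular for $\cD$. For every sufficiently small $s_0$ there are $\eta_0,C>0$
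such that, for $s\in[s_0/2,s_0]$ and $p\in\cU(s,\eta_0)$,
\begin{enumerate}[(a)]
\item $\cD_p:\cA_s(p)\to\cB_s$ has a linear right inverse of norm at most $C$;
\item $\cD_p:\cA_t(p)\to\cB_t$ is onto for every $0<t\leq s$.
\end{enumerate}
\end{prop}
\begin{proof}
We first construct an approximate right inverse $P_{p,t}:\cB_t\to\cA_t(p)$. Let
$K(z)=\frac1{2i}\cot\pi z$ be the Cauchy kernel of the cylinder. It is enough to treat an
element of $\cB_t$ with a single nonzero component $f$, defined on $A=A_j(t)$. Write
$R=R_{\alpha_j}$.

By Definition \ref{expanding}(ii) there is a smooth partition of unity
$\omega_0,\ldots,\omega_{N-1}$ on $S^1$ such that $R^l$ maps the support of $\omega_l$
into the interior of $I_j$. We can use the same one for all $p$ near $p_0$, and we regard
$\omega_l$ as a function of $\Re z$. For $z\in A$ set
\[ f_l(z)=\int_{\partial A}\omega_l(\zeta)f(\zeta)K(\zeta-z)\,d\zeta . \]
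Then $f=\sum f_l$, and $f_l$ is real on $S^1$. The function $f_l-\omega_lf$ is obtained by
integrating $f$ against the bounded kernel $(\omega_l(\zeta)-\omega_l(z))K(\zeta-z)$, so
$\|f_l\|_t\leq C\|f\|_t$. The function
$\tilde f(\zeta)=\sum_l(\omega_lf)(\zeta-l\alpha_j)$ on $\partial A$ is supported on
$I_j\pm ib_jt$, and its Cauchy integral is $g=\sum_lR^l_*f_l$. Writing
$\varphi=\varphi_{o_j}$, define $P_{p,t}f$ by
\[ v_j=-\sum_l\sum_{m=0}^{l-1}R_*^mf_l,\qquad
u_{a(o_j)}(z)=\sg(o_j)\int_{\partial A}\tilde f(\zeta)\,\varphi'(\zeta)^2
K(\varphi(\zeta)-z)\,d\zeta, \]
all other components being zero. We have $-v_j+R_*v_j=f-g$. It follows that
\[ \cD_pP_{p,t}=1+E_{p,t}, \]
where $E_{p,t}f$ is a signed sum of integrals of $\tilde f$ against the kernels
\[ \frac{\varphi'(\zeta)^2}{\varphi'(z)}K(\varphi(\zeta)-\varphi(z))-K(\zeta-z)
\qquad\text{and}\qquad
\frac{\varphi'(\zeta)^2}{\varphi_o'(z)}K(\varphi(\zeta)-\varphi_o(z)). \]
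Here $o$ runs over the other occurrences of $a(o_j)$. In the first kernel the poles
cancel, and its size is controlled by the $C^2$ norm of $\varphi$. The others are
controlled by \eqref{separation}. So all the kernels are bounded and holomorphic in $z$ on
the strips of parameter $t^+$. Thus $P_{p,t}$ is a bounded map to $\cA_t(p)$, and
$E_{p,t}$ is a bounded map $\cB_t\to\cB_{t^+}$. The bounds are uniform for $t\geq s_0/2$.
The same formulas show that, as operators on $\cB_s$,
\[ \|E_{p,s}-E_{p_0,s}\|\leq C\,d_s(p,p_0)\qquad\text{for } s\in[s_0/2,s_0]. \]

Take $s_0\leq s_*/2$. Since $p_0\in\cU(2s_0,0)$, the operators $E_{p_0,s}$ are uniformly
bounded from $\cB_s$ to $\cB_{\lambda s}$ for $s\in[s_0/2,s_0]$. Let $\Pi$ be the
truncation of Fourier series at a degree so large that $\|(1-\Pi)E_{p_0,s}\|\leq1/4$ on
$\cB_s$ for all these $s$. By regularity there is a linear map $S$ from the finite
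dimensional space $\im\Pi$ to $\cA_{2s_0}(p_0)$ with $\cD_{p_0}S=1$. If $\eta_0$ is small,
then $S$ is uniformly bounded as a map to $\cA_s(p)$, and $\cD_pS=1+O(\eta_0)$. Hence
\[ \cD_p(P_{p,s}-S\,\Pi E_{p_0,s})=1+(1-\Pi)E_{p_0,s}+O(\eta_0). \]
For small $\eta_0$ the right hand side is within $1/2$ of the identity, which proves (a).

For (b), the identity $f=\cD_pP_{p,t}f-E_{p,t}f$ reduces the statement for $t$ to the
statement for $t^+$. After finitely many steps we arrive at $s$, where (a) applies.
\end{proof}

For the rest of the section we fix $p_0,s_0,\eta_0$ as in Proposition \ref{linear}.

\subsection{The nonlinear equation}
For $p$ near $p_0$, define the error $e(p)$ by
\[ \id+e_j(p)=h_j^{-1}\rho(w_j)h_jR_{-\alpha_j}. \]

\begin{prop}
\label{newton}
Let $s_0/2\leq s'<s\leq s_0$ and $\eta<\eta_0$. There are $\eps_*,C'>0$ such that the
following hold for every $p\in\cU(s,\eta)$.
\begin{enumerate}[(a)]
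\item If $e(p)\in\cB_s$ and $\|e(p)\|_s\leq\eps_*$, there is a solution $\tilde p$ with
$d_{s'}(\tilde p,p)\leq C'\|e(p)\|_s$.
\item If $p$ is a solution and $U\in\cA_s(p)$ satisfies $\cD_pU=0$, then for small $\eps$
there are solutions $p_\eps$ with $d_{s'}(p_\eps,p+\eps U)=O(\eps^2)$ and
$d_{s'}(p_\eps,p)=O(\eps)$.
\end{enumerate}
If $\cD=D^0$, these solutions have the same $\alpha$ as $p$.
\end{prop}
\begin{proof}
Given $U$, set $\xi_o=\varphi_o^{-1}\circ(\id-u_{a(o)})\circ\varphi_o$. Let $\chi$ be the
partial map of $p$ for the prefix of $w_j$ made up of the occurrences $o^1,\ldots,o^i$. By
induction on $i$, the corresponding partial map of $p+U$ is
\[ \chi\circ\xi_{o^i}^{\sg(o^i)}\circ\cdots\circ\xi_{o^1}^{\sg(o^1)}\circ(\id+v_j). \]
Write this as $\chi\circ\Xi_j$ when the prefix is all of $w_j$. Then
\[ \id+e_j(p+U)=\Xi_j^{-1}\circ(\id+e_j(p))\circ
\bigl(\id+(R_{\alpha_j})_*v_j\bigr)\circ R_{-\beta_j}. \]
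Suppose $\|U\|_s$ and $\|e(p)\|_s$ are at most a small constant times $\delta$. The $C^2$
bound on $\varphi_o$ gives $\xi_o=\id-\varphi_o^*u_{a(o)}+O(\|U\|_s^2)$ on
$A_{j(o)}(s-\delta/2)$. Each formula above involves a bounded number of maps close to the
identity, so Cauchy's estimates give
\begin{align}
\label{est1}
d_{s-\delta}(p+U,p)&\leq C\delta^{-2}\|U\|_s,\\
\label{est2}
\|e(p+U)-e(p)-D_pU\|_{s-\delta}&\leq C\delta^{-1}\bigl(\|U\|_s+\|e(p)\|_s\bigr)^2,
\end{align}
uniformly on $\cU(s,\eta_0)$.

To prove (a), replace $p$ by $p+U$, where $U$ is the solution of $\cD_pU=-e(p)$ given by
Proposition \ref{linear}(a), and iterate. At the $m$-th step use
$\delta=2^{-m-1}(s-s')$. The norms $e_m$ of the successive errors satisfy
$e_{m+1}\leq C_12^me_m^2$, and the $m$-th step moves the configuration by at most
$C_14^me_m$. If $e_0$ is small, then $e_m\leq8^{-m}e_0$ by induction. So the iterates stay
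within distance $\eta_0$ of $p_0$, and they converge to the required solution.

For (b), \eqref{est2} shows that $p+\eps U$ has error $O(\eps^2)$ on slightly narrower
strips. Now apply (a) and \eqref{est1}.
\end{proof}

\subsection{Widening the strip}
We will perturb infinitely many times, and the limit has to be analytic. The following
result allows us to use tangent vectors which are holomorphic on strips of definite width.

\begin{prop}
\label{widen}
Let $s_0/2\leq s<s'\leq s_0$, let $p\in\cU(s',\eta_0)$ be a solution and let $\gamma\in F$.
If some tangent vector in $\ker\cD_p$ has $u(\gamma)\neq0$, then so does some tangent
vector in $\ker\cD_p\cap\cA_s(p)$.
\end{prop}
\begin{proof}
Fix $x_0\in S^1$ and suppose that $\mu(U)=u(\gamma)(x_0)$ vanishes on
$\ker\cD_p\cap\cA_s(p)$. We show that it vanishes on $\ker\cD_p$. We complexify all the
vector spaces. By Proposition \ref{linear}(a) there is a bounded functional $L$ on $\cB_s$
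such that
\begin{equation}
\label{factor}
\mu=L\circ\cD_p
\end{equation}
on $\cA_s(p)$. Let $\sigma\leq s$ be the infimum of the $t>0$ for which the restriction of
$L$ to trigonometric polynomials is bounded in the norm $\|\cdot\|_t$. Using Fourier
series, this restriction extends to a bounded functional on $\cB_t$ for each $t>\sigma$.
The extension agrees with $L$ on $\cB_{s'}$, and we denote it again by $L$.

For each generator $a$, the union of the sets $\varphi_o(A_{j(o)}(t))$ with $a(o)=a$ is
the region between two graphs. By Runge's theorem, any $U\in\cA_t(p)$ is therefore a
limit, in each norm $\|\cdot\|_{t'}$ with $t'<t$, of tangent vectors made of trigonometric
polynomials. Thus \eqref{factor} holds on $\cA_t(p)$ for $\sigma<t\leq s'$. Every tangent
vector lies in some $\cA_t(p)$, so it is enough to prove that $\sigma=0$.

Suppose $\sigma>0$. Let $L_j(z)$ be the value of $L$ on the function $K(z-\cdot)$ placed
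in the $j$-th component. This is holomorphic for $|\Im z|>b_j\sigma$. Applying
\eqref{factor} with $v_j=K(z-\cdot)$ gives
\begin{equation}
\label{periodic}
L_j(z+\alpha_j)=L_j(z).
\end{equation}
Let $z_0\in I_j\pm ib_j\sigma$ and $\varphi=\varphi_{o_j}$. For $z$ near $z_0$ with
$|\Im z|>b_j\sigma$, apply \eqref{factor} to the tangent vector whose only nonzero
component is $u_{a(o_j)}=K(\varphi(z)-\cdot)$. By \eqref{separation}, it lies in
$\cA_t(p)$ for some $t>\sigma$. We have
\[ \varphi^*u_{a(o_j)}=\varphi'(z)^{-2}K(z-\cdot)+g_z, \]
where $g_z(\zeta)$ is holomorphic in $(z,\zeta)\in A_j(s')^2$. The left hand side of
\eqref{factor} and the term $L(g_z)$ are holomorphic in $z$ on a full neighborhood of
$z_0$. By \eqref{separation}, so are the terms coming from the other occurrences of$a(o_j)$. Hence $L_j$ continues analytically across $z_0$.

By \eqref{periodic} and Definition \ref{expanding}(ii), $L_j$ continues across every point
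of the two circles $|\Im z|=b_j\sigma$. On each half-cylinder, $L_j$ is a power series in
$e^{\pm2\pi iz}$ whose coefficients are, up to a constant factor, the values of $L$ on the
functions $e^{\mp2\pi imx}$, $m\geq1$. These series therefore converge beyond the two
circles, and so $L$ is bounded on trigonometric polynomials for some $t<\sigma$. This
contradicts the definition of $\sigma$.
\end{proof}

\subsection{Tangent vectors with poles}
Let $p\in\cU(s,\eta_0)$ be a solution, with $s\in[s_0/2,s_0]$. Fix $x\in S^1$ which is not
fixed by any nontrivial element of $\rho(F)$. By analyticity, this excludes only countably
many points.

Let $Y$ be the set of pairs $(a,\psi)$, where $a$ is a generator and $\psi\in\rho(F)$. Let
$X$ be the disjoint union of the sets $X_j=h_j^{-1}\rho(F)$. Since $p$ is a solution,
$X_j$ is invariant under composition on the left with $R_{\alpha_j}$. The \emph{height} of
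$\theta\in X_j$ is
\[ H(\theta)=\theta'(x)/b_j. \]
For finitely supported functions $c:Y\to\R$ and $d:X\to\R$, define
\[ \partial(c,d)(\theta)=\sum_{j(o)=j}\sg(o)\,c(a(o),\varphi_o\theta)-d(\theta)
+d(R_{\alpha_j}^{-1}\theta)\qquad(\theta\in X_j). \]
We call $(c,d)$ \emph{closed below $M$} if $\partial(c,d)(\theta)=0$ whenever
$H(\theta)\leq M$.

For $y>0$ let $\kappa(\zeta)=\cot\pi(\zeta-x-iy)+\cot\pi(\zeta-x+iy)$. This is a real
analytic vector field with simple poles at $x\pm iy$. Let $U_y(c,d)$ be the tangent vector
given by
\[ u_a=\sum_\psi c(a,\psi)\,\psi_*\kappa,\qquad
v_j=\sum_{\theta\in X_j}d(\theta)\,\theta_*\kappa,\qquad\beta=0. \]
By the choice of $x$, if $\psi\in\rho(F)$ is not the identity, then $\psi_*\kappa$ has no
pole near $x+iy$ when $y$ is small.

\begin{lemma}
\label{poles}
If $(c,d)$ is closed below $2M$, then for all small $y$ there is $U\in\ker\cD_p$ with
$U-U_y(c,d)\in\cA_{My}(p)$.
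\end{lemma}
\begin{proof}
By \eqref{defD}, the $j$-th component of $\cD_pU_y(c,d)$ is the finite sum
\[ \sum_{\theta\in X_j}\partial(c,d)(\theta)\,\theta_*\kappa. \]
Each $\theta_*\kappa$ is meromorphic on a strip independent of $y$, and its poles are at
distance $b_jH(\theta)y+O(y^2)$ from $S^1$. So $\cD_pU_y(c,d)\in\cB_{My}$ for small $y$,
and Proposition \ref{linear}(b) provides the correction.
\end{proof}

The next lemma will supply the pairs $(c,d)$. A pair $\Psi=(\Psi_Y,\Psi_X)$ of finitely
supported functions on $Y$ and $X$ defines the functional
$\Psi(c,d)=\sum\Psi_Yc+\sum\Psi_Xd$.

\begin{lemma}
\label{duality}
Suppose that $\Psi\neq0$ and that, for some $M$, it vanishes on all pairs which are closed
below $M$. Then there are $j$, an element $\theta\in X_j$ and a function $\Lambda:X\to\R$
with $\Lambda(\theta)\neq0$ such that the elements $\theta_l=R_{\alpha_j}^l\theta$,
$l\in\Z$, satisfy
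\begin{enumerate}[(a)]
\item $\Lambda(\theta_{l+1})-\Lambda(\theta_l)=\Psi_X(\theta_l)$;
\item $\Psi_Y(a(o_j),\varphi_{o_j}\theta_l)=\pm\Lambda(\theta_l)$ whenever
$\theta_l(x)\in I_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
The functional $\Psi$ factors through the linear map which sends $(c,d)$ to the
restriction of $\partial(c,d)$ to $\{H\leq M\}$. So there is a nonzero function $\Lambda$,
supported in $\{H\leq M\}$, with
$\Psi(c,d)=\sum_\theta\Lambda(\theta)\,\partial(c,d)(\theta)$. Comparing the coefficients
of $d$ gives (a), for any $\theta$. Comparing those of $c$ gives
\begin{equation}
\label{edgeeq}
\Psi_Y(a,\psi)=\sum_{a(o)=a}\sg(o)\,\Lambda(\varphi_o^{-1}\psi).
\end{equation}
Choose $\theta$ in the support of $\Lambda$ such that $\lambda H(\theta)$ exceeds the
supremum of $H$ on that support. All the $\theta_l$ have the same height as $\theta$. If
$\theta_l(x)\in I_j$ and $o\neq o_j$ is an occurrence of $a(o_j)$, then Definition
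\ref{expanding}(i) gives
$H(\varphi_o^{-1}\varphi_{o_j}\theta_l)>\lambda H(\theta)$. So for
$\psi=\varphi_{o_j}\theta_l$ only the term $o=o_j$ survives in \eqref{edgeeq}, which
proves (b).
\end{proof}

\section{Faithful actions of the Dehn fillings.}

We will use three known results. The first two concern linearization.

\begin{thm}[Herman \cite{He2}, Yoccoz \cite{Yo}]
\label{HY}
An element of $G$ with Diophantine rotation number is conjugate in $G$ to a rotation.
\end{thm}

\begin{thm}[Arnold \cite{Ar}]
\label{arnold}
Let $\Delta_c$ be the set of $\alpha$ with $\dist(m\alpha,\Z)\geq c/m^2$ for all $m\geq1$.
Given $c,\delta,\sigma>0$ there is $\eps>0$ with the following property. If $f\in G$ is
within $\eps$ of a rotation on the strip $|\Im z|<\sigma$ and has rotation number
$\alpha\in\Delta_c$, then $f=hR_\alpha h^{-1}$ for some $h\in G$ with $|h'-1|\leq\delta$.
\end{thm}

The third is a consequence of Heuer's construction of extremal quasimorphisms.

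\begin{thm}[Heuer \cite{Heu}]
\label{heuer}
For every nontrivial $w\in[F,F]$ there is an action of $F$ on $\R$, by increasing
homeomorphisms commuting with $x\mapsto x+1$, in which $w$ has nonzero translation number.
\end{thm}

Indeed, Heuer constructs a homogeneous quasimorphism which is at least $1$ on $w$ and
whose coboundary represents the real bounded Euler class of an action of $F$ on the
circle. Up to sign, it differs from the translation number of a lifted action by a
homomorphism $F\to\R$, and this homomorphism vanishes on $w$.

\subsection{Moving the rotation numbers}
We first find a solution at which the angles $\alpha_j$ can be varied independently.

\begin{prop}
\label{angles}
Let $p_0$ be a solution with $\rho$ injective and all $\alpha_j$ Diophantine. Then there
are solutions arbitrarily $C^1$-close to $p_0$ which are regular for $D^0$.
\end{prop}
\begin{proof}
By Lemma \ref{faithfulexp}, $p_0$ is expanding. Since the $\alpha_j$ are irrational, every
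tuple of trigonometric polynomials is of the form $D_{p_0}(0,v,\beta)$ with the $v_j$
trigonometric polynomials. So $p_0$ is regular for $D$, and section 3 applies with
$\cD=D$.

For a configuration $p$ let $q_o=((\varphi_o^{-1})')^2$. Define a linear map $Q(p)$ from
$\R^r$ to $k$-tuples of analytic functions by
\[ (Q(p)\tau)_a=\sum_{a(o)=a}\sg(o)\,\tau_{j(o)}\,q_o. \]
A change of variables gives
\begin{equation}
\label{means}
\sum_j\tau_j\int_{S^1}\sum_{j(o)=j}\sg(o)\,\varphi_o^*u_{a(o)}
=\sum_a\int_{S^1}(Q(p)\tau)_a\,u_a .
\end{equation}
Write $Q_0=Q(p_0)$, and let $\dot Q(U)$ be the derivative of $Q(p_0+\eps U)$ at $\eps=0$.
Explicitly,
\[ (\dot Q(U)\tau)_a=-\sum_{a(o)=a}\sg(o)\,\tau_{j(o)}\,(2B_o'q_o+B_oq_o'),\qquad
B_o=(\varphi_o)_*v_{j(o)}-\rho(f_o)^*u(f_o). \]

\emph{Step 1. For $\tau\neq0$, the map $U\mapsto\dot Q(U)\tau$ has infinite rank on
$\ker D_{p_0}$.}
Choose a generator $a$ appearing in some $w_j$ with $\tau_j\neq0$. For $U=U_y(c,d)$, each
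$B_o$ is a linear combination of the fields $\psi_*\kappa$ with $\psi\in\rho(F)$. Let
$B_o(c,d)$ be the coefficient corresponding to $\psi=\id$. It equals $d(\varphi_o^{-1})$
plus a fixed finite linear combination of values of $c$. Set
\[ \Psi(c,d)=\sum_{a(o)=a}\sg(o)\,\tau_{j(o)}\,q_o(x)\,B_o(c,d). \]
Then $\Psi_X$ is nonzero, and it is supported on the elements $\varphi_o^{-1}$ with
$a(o)=a$.

The conclusion of Lemma \ref{duality} cannot hold for this $\Psi$. Indeed, the $\theta_l$
are all distinct and $\Psi_Y$ has finite support. So (b) gives $\Lambda(\theta_l)=0$ for
some arbitrarily large positive $l$ and some arbitrarily large negative $l$. By Lemma
\ref{faithfulexp}(a), at most one $\theta_l$ is in the support of $\Psi_X$. So by (a) the
sequence $\Lambda(\theta_l)$ changes value at most once. It is therefore identically zero,
whereas $\Lambda(\theta_0)\neq0$.

Hence for every $M$ there is a pair $(c,d)$ closed below $2M$ with $\Psi(c,d)\neq0$. Choose
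$M$ so large that, for small $y$ and all $V\in\cA_{My}(p_0)$, the functions $\dot Q(V)\tau$
are holomorphic on $|\Im z|<2y$. Let $U$ be given by Lemma \ref{poles}. Then
$(\dot Q(U)\tau)_a$ is meromorphic on that strip. Its coefficient of $(z-x-iy)^{-2}$ tends
to a nonzero multiple of $\Psi(c,d)$ as $y\to0$. We thus obtain functions with poles
arbitrarily close to $S^1$, and these cannot lie in a finite dimensional space of analytic
functions.

\emph{Step 2. There is $U\in\ker D_{p_0}$ such that $\dot Q(U)$ induces an injection of
$\ker Q_0$ into the cokernel of $Q_0$.}
Choose $U$ for which the induced map has the largest rank, and suppose that it kills some
$\tau\neq0$. By Step 1 there is $V\in\ker D_{p_0}$ with
$\dot Q(V)\tau\notin\im Q_0+\im\dot Q(U)$. Adding a small multiple of $V$ to $U$ then
increases the rank, which is a contradiction.

\emph{Step 3.} Take $s_0$ so small that $U\in\cA_{s_0}(p_0)$. Let
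$p_\eps\in\cU(3s_0/4,\eta_0)$, for small $\eps>0$, be the solutions given by Proposition
\ref{newton}(b). They are expanding, and
\[ Q(p_\eps)=Q_0+\eps\dot Q(U)+O(\eps^2). \]
Let $\cT$ be a finite dimensional space of tuples $(u_a)$ of trigonometric polynomials
which separates the points of $\im Q_0+\im\dot Q(U)$ under integration. By Step 2, the
norm of $Q(p_\eps)\tau$ as a functional on $\cT$ is at least $c\,\eps|\tau|$, for some
$c>0$.

For $u\in\cT$ let $f=D_{p_\eps}(u,0,0)$, and let $\bar f\in\R^r$ be its mean value. By
\eqref{means}, the linear map $u\mapsto\bar f$ has $r$ singular values which are all at
least $c\,\eps$. The functions $f$ are bounded in $\cB_{3s_0/4}$, uniformly in $\eps$. So
the part of their Fourier series above degree $(\log\eps)^2$ has norm $o(\eps)|u|$ in
$\cB_{s_0/2}$.

The angles of $p_\eps$ are within $O(\eps)$ of Diophantine numbers. Hence none of them is
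a rational number with denominator at most $(\log\eps)^2$. We can therefore find
trigonometric polynomials $v_j$, depending linearly on $u$, such that
\[ \|D_{p_\eps}(u,v,\bar f)\|_{s_0/2}=o(\eps)|u|. \]
Correcting by the right inverse of Proposition \ref{linear}(a), we obtain a linear map
$\cT\to\ker D_{p_\eps}\cap\cA_{s_0/2}(p_\eps)$ whose $\beta$-component is
$\bar f+o(\eps)|u|$. For small $\eps$ this component is onto $\R^r$.

Thus any element of $\cA_{s_0/2}(p_\eps)$ can be changed by an element of
$\ker D_{p_\eps}$ so as to have $\beta=0$. Since $D_{p_\eps}$ maps $\cA_{s_0/2}(p_\eps)$
onto $\cB_{s_0/2}$, so does $D^0_{p_\eps}$.
\end{proof}

\subsection{Removing the kernel}
Let $\cN\subset F$ be the normal closure of $w_1^{n_1},\ldots,w_r^{n_r}$, and let $W$ be
the largest of the lengths of the $w_j$.

\begin{prop}
\label{kernel}
In the situation of Proposition \ref{linear} with $\cD=D^0$, let $p\in\cU(s,\eta_0)$ be a
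solution such that each $\rho(w_j)$ has order exactly $n_j$. Assume that $\ker\rho$
contains no nontrivial element of length at most $2NW$. If $\gamma$ is a shortest element
of $\ker\rho\setminus\cN$, then some $U\in\ker D^0_p$ has $u(\gamma)\neq0$.
\end{prop}
\begin{proof}
Let $\bar\gamma$ be the loop with label $\gamma$ which starts at the identity in the
Cayley graph of $\rho(F)$. This loop is isometrically embedded. Indeed, a shortcut would
express $\gamma$ as a product of conjugates of two shorter elements of $\ker\rho$, and
these lie in $\cN$.

Identify $(a,\psi)\in Y$ with the edge from $\psi^{-1}$ to $\psi^{-1}\rho(a)$. Let
$\Psi_Y$ be the signed indicator function of the edges of $\bar\gamma$, and let
$\Psi_X=0$. The cocycle rule gives
\[ u(\gamma)=\sum_{(a,\psi)\in Y}\Psi_Y(a,\psi)\,\psi^*u_a. \]
Choose $M$ so large that, for small $y$, the right hand side is holomorphic on
$|\Im z|<2y$ for every tangent vector in $\cA_{My}(p)$. Suppose there is a pair $(c,d)$
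closed below $2M$ with $\Psi(c,d)\neq0$. For the vector $U$ of Lemma \ref{poles}, the
residue of $u(\gamma)$ at $x+iy$ is then $\Psi(c,d)$ times that of $\kappa$. So
$u(\gamma)\neq0$, as required.

If there is no such pair, Lemma \ref{duality} applies. By (a), $\Lambda(\theta_l)$ is a
nonzero constant. Write $\theta=h_j^{-1}\rho(g)^{-1}$, so that
\[ \varphi_{o_j}\theta_{-l}=\rho(g\,w_j^l\,f_{o_j})^{-1}. \]
By (b) and Definition \ref{expanding}(ii), among any $N$ consecutive integers there is an
$l$ for which the vertex $\rho(gw_j^lf_{o_j})$ lies on $\bar\gamma$.

Consider the bi-infinite path through $\rho(g)$ with label $\cdots w_jw_j\cdots$. We have
just seen that it is a union of segments of length at most $NW$ with both endpoints on
$\bar\gamma$. Since $\bar\gamma$ is isometrically embedded, the endpoints of such a
segment are also joined by an arc of $\bar\gamma$ of length at most $NW$. The segment and
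the arc have reduced labels, and there are no relations of length at most $2NW$, so they
coincide. The whole path therefore runs around $\bar\gamma$ without backtracking. Hence
$w_j^{n_j}$ is conjugate in $F$ to a nonzero power of $\gamma$.

As $w_j$ is not a proper power, it follows that $\gamma$ is conjugate to a power of $w_j$.
The exponent is divisible by $n_j$ because $\rho(\gamma)=\id$. So $\gamma\in\cN$, which is
a contradiction.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{criterion}]
By Theorem \ref{HY}, $\rho$ is part of a solution, and this solution is expanding by Lemma
\ref{faithfulexp}. Fix data as in Definition \ref{expanding}. By Proposition \ref{angles}
there is a nearby solution which is regular for $D^0$ and expanding with the same data,
and in which no nontrivial element of length at most $2NW$ acts trivially. Call it $p_0$,
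and take $s_0,\eta_0$ as in Proposition \ref{linear} for $\cD=D^0$. After decreasing
$\eta_0$, the condition on short elements holds throughout $\cU(s_0/2,\eta_0)$.

Any given interval contains a reduced fraction with denominator $n$, for all large $n$.
Indeed, by inclusion and exclusion, an interval of length $\delta$ contains
$\delta\phi(n)+O(2^{\nu(n)})$ of them, where $\phi$ is Euler's function and $\nu(n)$ is the
number of primes dividing $n$. So when all the $n_j$ are large, we can replace each angle
of $p_0$ by a very close reduced fraction with denominator $n_j$. The error of the new
configuration is a small constant. Proposition \ref{newton}(a) then gives a solution
$p_1\in\cU(s_1,\eta_1)$, with $s_1>s_0/2$ and $\eta_1<\eta_0$, in which each $w_j$ has
order exactly $n_j$.

List the elements of $F\setminus\cN$ as $\gamma_1,\gamma_2,\ldots$, in order of length. We
construct solutions $p_m\in\cU(s_m,\eta_m)$ with the same angles as $p_1$, with $s_m>s_0/2$
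and $\eta_m<\eta_0$, in which $\gamma_1,\ldots,\gamma_{m-1}$ act nontrivially.

If $\gamma_m$ acts nontrivially in $p_m$, let $p_{m+1}=p_m$. Otherwise $\gamma_m$ is a
shortest element of the kernel outside $\cN$. Choose $s_0/2<s_{m+1}<s<s_m$. By Propositions
\ref{kernel} and \ref{widen} there is $U\in\cA_s(p_m)$ with $D^0_{p_m}U=0$ and
$u(\gamma_m)\neq0$. In the solutions given by Proposition \ref{newton}(b), the element
$\gamma_m$ acts by $\id+\eps u(\gamma_m)+O(\eps^2)$. Let $p_{m+1}$ be one of them, with
$\eps\neq0$ small.

The distance $d_{s_{m+1}}(p_{m+1},p_m)$ can be made as small as we please. We make it less
than $2^{-m}$ and less than $\eta_0-\eta_m$. We also make it so small that, for each
$i<m$, the $C^0$ distance from the action of $\gamma_i$ to the identity remains more than
half of its value in $p_{i+1}$. Then the $p_m$ converge for $d_{s_0/2}$ to a solution. The
corresponding homomorphism $F\to G$ has kernel exactly $\cN$.
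\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We check the hypothesis of Theorem \ref{criterion}. Free $k$-tuples are dense in
$PSL_2(\R)^k$. So there are $g_1,\ldots,g_k\in G$ which freely generate a free group and
are as close to the identity as we wish on the strip $|\Im z|<1$. Let $\rho_t$, for
$t\in[0,1]$, be an analytic family of actions with $\rho_0(a_i)=g_i$. Each nontrivial
element of $F$ acts trivially for only finitely many $t$, so $\rho_t$ is injective for all
but countably many $t$. It is therefore enough to find such a family in which all the
$\rho_t(w_j)$ have Diophantine rotation number for uncountably many $t$. We work with
lifts to $\R$.

Suppose that (ii) holds. We use a measure estimate in the manner of Arnold and Herman
\cite{Ar,He1}. Choose a homomorphism $\ell:F\to\Z$ with $\ell_j=\ell(w_j)\neq0$ for all
$j$, and set $\rho_t(a_i)=R_{t\ell(a_i)}g_i$. Let $T_j(t)$ be the translation number of
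$\rho_t(w_j)$. It is continuous in $t$, and $T_j(1)-T_j(0)=\ell_j$.

Given $\delta>0$, choose $c$ such that $\Delta_c\cap[0,1]$ has measure at least
$1-\delta$, and let $J_j=T_j^{-1}(\Delta_c)$. Then $T_j(J_j)$ has measure at least
$(1-\delta)|\ell_j|$. If the $g_i$ are close enough to the identity, then
$|\partial_t\rho_t(w_j)|\leq(1+\delta)|\ell_j|$, and Theorem \ref{arnold} applies to
$\rho_t(w_j)$ for every $t\in J_j$. Conjugating $\rho_{t'}(w_j)$ by the map which
linearizes $\rho_t(w_j)$, we see that
\[ |T_j(t')-T_j(t)|\leq\frac{1+\delta}{1-\delta}\,|\ell_j|\,|t'-t|
\qquad\text{for } t\in J_j,\ t'\in[0,1]. \]
Hence $J_j$ has measure at least $(1-\delta)^2/(1+\delta)$. For small $\delta$ the set
$J_1\cap\cdots\cap J_r$ has positive measure, as required.

It remains to treat the case where $r=1$ and $w_1\in[F,F]$. The translation number is
continuous in the $C^0$ topology, so the action in Theorem \ref{heuer} can be taken to be
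analytic. Let $\tilde g_i$ be the image of $a_i$ in this action, and set
$\rho_t(a_i)=(1-t)g_i+t\tilde g_i$. If the $g_i$ are close to the identity, the
translation number of $\rho_t(w_1)$ takes different values at $t=0$ and $t=1$. So it takes
uncountably many Diophantine values.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
(a) We may assume $d\geq3$. Let $F=\langle a,b\rangle$, let $r>2d^2$, and take the words
$a,b,ab,a^2b,\ldots,a^{r-2}b$. Let the $n_j$ be distinct large primes. By Theorem
\ref{main}, the hyperbolic group $\Gamma=\Gamma(n_1,\ldots,n_r)$ embeds in $G$. It has
property FA because $a$, $b$ and $ab$ have finite order \cite[I.6.5]{Se}.

We claim that every homomorphism $\Gamma\to GL_d(\C)$ kills some $w_j$. Since $r>2d^2$,
the traces of the $w_j$ on $GL_d\times GL_d$ satisfy a nonzero polynomial relation with
rational coefficients. This relation does not depend on the $n_j$.

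Suppose that $w_j$ has nontrivial image. Its trace is then a sum of $d$ roots of unity of
order dividing $n_j$, not all equal to $1$. As $n_j$ is prime, the sum determines these
roots with their multiplicities. Its stabilizer in the Galois group of the cyclotomic
field permutes the nontrivial roots freely, and so has order at most $d$. The trace
therefore has degree at least $(n_j-1)/d$ over $\Q$. The cyclotomic fields belonging to
distinct primes are linearly disjoint. So if no $w_j$ is killed, the traces cannot satisfy
our relation once every $(n_j-1)/d$ exceeds its degree. This proves the claim.

For large $n_j$, no $w_j$ is central in $\Gamma$, since its nontrivial commutators with
$a$ and $b$ survive. The claim shows first that $\Gamma$ does not embed in $GL_d(\C)$. The
adjoint representation of a covering group of $PSL_2(\R)$ has dimension $3$ and central
kernel, so $\Gamma$ does not embed in such a group either.

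(b) By Theorem \ref{main}, the group
\[ \langle a_1,\ldots,a_q\mid a_i^{2n},\ (a_ia_j)^n\ \ (i<j)\rangle \]
embeds in $G$ for large $n$. Consider its Cayley complex, with cells having the same
boundary identified. This is a simply connected complex of $2n$-gons. Each ordered pair of
generators appears exactly once as a pair of consecutive letters in the cyclic words $a_i$
and $a_ia_j$. So every vertex link is the complete bipartite graph $K_{q,q}$. The complex
is therefore Bourdon's building $I_{2n,q}$, whose boundary is the Menger curve \cite{Bo},
and our group is a uniform lattice of it. Finally, Haglund \cite{Ha} proved that all
uniform lattices of $I_{m,q}$ are commensurable when $m\geq6$.
\end{proof}

\begin{remark}
\label{necessary}
For large $m$ and $n$, the group $\langle a,b\mid a^n,(a^{-1}bab^{-1})^m\rangle$ has no
faithful action on $S^1$ by orientation preserving homeomorphisms. Indeed, given an
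action, choose lifts $\tilde a$ and $\tilde b$ to $\R$. The maps $\tilde a$ and
$\tilde b\tilde a\tilde b^{-1}$ have the same $n$-th power, which is an integer
translation. So neither is everywhere larger than the other, and $a^{-1}bab^{-1}$ has a
fixed point. Since this element has finite order, it acts trivially. Thus the hypothesis
(ii) of Theorem \ref{main} cannot simply be dropped.
\end{remark}

\end{document}
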